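\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{result}{Result}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}[1]{\mathbf{1}[#1]}

\title{Round-Optimal Combinatorial Auctions via Gradual Sampling,\\ and the Cost of Truthfulness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
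In a combinatorial auction, $m$ items are divided among $n$ bidders with private valuations. We study how many rounds of simultaneous, polynomially long messages are needed to find a good allocation when the valuations are XOS. Logarithmically many rounds were known to give a polylogarithmic approximation. The known ways to make the ratio constant, or to keep it polylogarithmic and be truthful, take polynomially many rounds.

We resolve both cases. First, we adapt the slowly increasing sampling probabilities that Dhulipala, Dinitz, \L\k{a}cki and Mitrovi\'c used for parallel set cover. For every fixed $\eps>0$, this gives a deterministic protocol that obtains a $1-1/e-\eps$ fraction of the optimal welfare in $O(\log m/\log\log m)$ rounds. Both the ratio and the number of rounds match known lower bounds.

Second, we show that there is no truthful counterpart. For $m=n^6$, every $r$-round mechanism that is truthful, even only in expectation, has approximation ratio $\Omega(n/(r\log n))$. This is tight up to a factor of $O(\log^2 n)$, and it answers a question of Dobzinski, Nisan and Oren (STOC 2014) in the negative.
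\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Welfare maximization in combinatorial auctions is a basic problem of algorithmic game theory. There are $m$ items and $n$ bidders, each bidder has a value for every bundle of items, and we want to divide the items so as to maximize the total value. A valuation can take exponentially many bits to describe, so the bidders cannot simply report it. One of the most studied classes is that of \emph{XOS} valuations, which are maxima of additive functions and include all monotone submodular valuations. For this class, polynomial communication suffices to obtain a $1-1/e$ fraction of the optimum~\cite{DS06,Fei09}, and any larger constant requires exponential communication~\cite{DNS10}. There are also truthful mechanisms with polylogarithmic and better ratios~\cite{DNS12,KV12,Dob16a,AS19}.

These methods are sequential. They solve a linear program through a long series of queries, or they approach the bidders one at a time. Dobzinski, Nisan and Oren~\cite{DNO14} asked how much of this interaction is necessary. They showed that $O(\log m)$ rounds of simultaneous messages give a polylogarithmic approximation, and Assadi~\cite{Ass17} showed that $\Omega(\log m/\log\log m)$ rounds are needed for it. Two questions remained.
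\begin{enumerate}
\item Can a constant fraction of the welfare, ideally $1-1/e$, be obtained in few rounds?
\item Can a \emph{truthful} mechanism obtain a polylogarithmic approximation in $O(\log n)$ rounds? This question is posed explicitly in~\cite{DNO14}.
\end{enumerate}

We answer the first question with an idea from parallel set cover. Dhulipala, Dinitz, \L\k{a}cki and Mitrovi\'c~\cite{DDLM24} parallelize greedy algorithms by sampling candidates with a probability that starts very small and grows geometrically. They show that few sampled candidates collide, however an adversary deletes candidates in between. Collisions are also the difficulty in auctions, since bidders who speak at the same time may all ask for the same items. In our protocol, every possible request has its own sampling probability, which can only grow gradually.

It is natural to hope that the same idea parallelizes the sequential truthful mechanisms. We show that no idea does. With $r$ rounds, a truthful mechanism can do little better than to pick $r$ bidders at random and ignore the rest.

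\subsection{Our Contribution}

We use the blackboard model of~\cite{DNO14}. In each round, all bidders simultaneously write a message that everyone can read. After the last round, a referee computes an allocation from the messages. Local computation is not restricted. Unless stated otherwise, messages have $\poly(m,n)$ bits. A protocol has \emph{ratio} $\alpha\ge1$ if its expected welfare is always at least $1/\alpha$ times the optimum.

\begin{table}[t]
\centering
\begin{tabular}{ccccc}
\toprule
Ref. & Truthful & Bound & Ratio & Rounds\\
\midrule
\cite{DNS10} & No & Upper & $2$ & $n$\\
\cite{DS06,Fei09} & No & Upper & $e/(e-1)$ & $\poly(m,n)$\\
\cite{DNO14} & No & Upper & $\tilde O(r\cdot m^{1/(r+1)})$ & $r$\\
\cite{Ass17} & No & Lower & $\poly\log m$ & $\Omega(\log m/\log\log m)$\\
Here & No & Upper & $e/(e-1)+\eps$ & $O(\log m/\log\log m)$\\
\midrule
Folklore & Yes & Upper & $n$ & $1$\\
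\cite{KV12} & Yes & Upper & $O(\log m)$ & $O(n)$\\
Here & Yes & Lower & $\Omega(n/(r\log n))^{\dagger}$ & $r$\\
\bottomrule
\end{tabular}
\caption{Welfare maximization for XOS bidders with polynomial communication. Here $\eps>0$ is a constant. The folklore mechanism sells all items together in a second-price auction. The bound marked $\dagger$ is stated for $m=n^6$.}\label{tab:results}
\end{table}

\paragraph*{Protocols without incentives}
Our first result attains the best possible ratio in the best possible number of rounds.

\begin{result}[Theorem~\ref{thm:protocol} rephrased]\label{res:protocol}
For every constant $\eps>0$, there is a deterministic protocol for any number of XOS bidders that obtains a $1-1/e-\eps$ fraction of the optimal welfare in $O(\log m/\log\log m)$ rounds, with messages of $\poly(m)$ bits.
\end{result}

To our knowledge, no constant ratio was previously known in polylogarithmically many rounds. The lower bound of~\cite{Ass17} holds for XOS bidders and for randomized protocols. Hence the round complexity of every constant ratio above $e/(e-1)$ is $\Theta(\log m/\log\log m)$. Table~\ref{tab:results} compares the bounds.

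\paragraph*{Truthful mechanisms}
Our second result holds for truthfulness in expectation, so it also covers deterministic and universally truthful mechanisms.

\begin{result}[Theorem~\ref{thm:lower} rephrased]\label{res:lower}
Let $m\ge n^6$. If a mechanism for XOS bidders is truthful in expectation, has ratio $\alpha$, and uses $r$ rounds of $C$-bit messages, then
\[
\alpha\cdot r=\Omega\left(\frac{n}{\log (Cn)}\right).
\]
\end{result}

Take $m=n^6$ and polynomial communication. Then $O(\log n)$ rounds force the ratio $\Omega(n/\log^2 n)$, which answers the question of~\cite{DNO14}. The whole trade-off is tight up to a factor of $O(\log^2n)$. Indeed, the mechanism of Krysta and V\"ocking~\cite{KV12} approaches each bidder once, and running it on $\Theta(r)$ random bidders gives ratio $O((n/r)\log m)$ for $r\le n$. In terms of $m$ alone, a polylogarithmic ratio requires $\tilde\Omega(m^{1/3})$ rounds, and polylogarithmically many rounds force the ratio $\tilde\Omega(m^{1/5})$ (Corollary~\ref{cor:items}).

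The two results together show that, with logarithmically many rounds, truthfulness raises the best ratio from a constant to a polynomial. We do not know whether Result~\ref{res:lower} extends to submodular bidders.

\subsection{Further Related Work}

\paragraph*{Auctions with limited interaction}
The works closest to ours are~\cite{DNO14,Ass17}. Alon, Nisan, Raz and Weinstein~\cite{ANRW15} proved a multi-round lower bound for unit-demand bidders, and Braverman, Mao and Weinberg~\cite{BMW18} studied one-round protocols for two bidders. Our bidders report greedy lists of bundles with limited overlap, as in~\cite{DNO14}. Hiding one useful bundle among exponentially many is also an idea from~\cite{DNO14,Ass17}. Lemma~\ref{lem:elimination} is a round elimination argument~\cite{MNSW98,SV08} in the multiparty form of~\cite{ANRW15,Ass17}.

\paragraph*{Parallel covering and packing}
Our starting point is the set sampling process of~\cite{DDLM24}, which we recall in Section~\ref{sec:overview}. We combine it with several known tools. The outer loop is the continuous greedy algorithm~\cite{Von08}. Evaluating the gradient at an upper bound on the next iterate is an idea we take from Ene, Nguyen and Vladu~\cite{ENV19}. Multiplicative limits on the growth of variables are common in parallel and distributed packing algorithms~\cite{LN93,AKR07}. A polylogarithmic growth factor was used to save a $\log\log$ factor in distributed vertex cover~\cite{BCS17}. The final rounding is that of~\cite{DS06,Fei09}.

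\paragraph*{Lower bounds for truthful mechanisms}
Assadi, Khandeparkar, Saxena and Weinberg~\cite{AKSW20}, building on Dobzinski~\cite{Dob16b}, separated the communication complexity of deterministic truthful mechanisms from that of general protocols for two XOS bidders. Ron, Thomas, Weinberg and Zhang~\cite{RTWZ24} obtained a separation beyond two bidders. These results allow any number of rounds, and the gaps in the ratio are constant factors. In the value oracle model, polynomial gaps are known for submodular bidders~\cite{Dob11,DV11}. From those two papers we take the principle that a truthful mechanism must serve each bidder optimally, even in respects that do not matter for the welfare.

\subsection{Outline}
Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:overview} presents the protocol, states the two properties of its sampling probabilities that we need, and sketches the lower bound. Section~\ref{sec:approx} derives Result~\ref{res:protocol} from these properties, and Section~\ref{sec:quota} proves them. Section~\ref{sec:lower}, which can be read independently, proves Result~\ref{res:lower}.

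\section{Preliminaries}\label{sec:prelim}

The set of items is $[m]=\{1,\dots,m\}$. A valuation $v:2^{[m]}\to\mathbb{R}_{\ge0}$ is \emph{XOS} if for every set $S$ there is an additive function $\phi$ with nonnegative coefficients such that $\phi(S)=v(S)$ and $\phi(S')\le v(S')$ for all $S'$. We call $\phi$ a \emph{clause} for $S$. XOS valuations are monotone and subadditive, and a sum of XOS valuations is XOS.

An \emph{allocation} is a tuple of disjoint sets $A_1,\dots,A_n\subseteq[m]$. Its \emph{welfare} is $\sum_i v_i(A_i)$, and $\OPT$ denotes the maximum welfare. We assume that the values $v_i(\{j\})$ can be written with $\poly(m)$ bits.

\subparagraph*{Protocols and mechanisms.}
The message of a bidder depends on her valuation and on the messages of earlier rounds. A randomized protocol may also use public and private coins, and the referee sees the public ones. We write $A_i(v_i,v_{-i})$ for the random bundle of bidder $i$, where $v_{-i}$ lists the other valuations.

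A \emph{mechanism} is a protocol together with expected payments $\pi_i(v_i,v_{-i})\in\mathbb{R}$. We do not require the protocol to compute the payments. The mechanism is \emph{truthful in expectation} if for all $i$ and all XOS valuations $v_i,v_i',v_{-i}$,
\[
\E[v_i(A_i(v_i,v_{-i}))]-\pi_i(v_i,v_{-i})\ \ge\ \E[v_i(A_i(v'_i,v_{-i}))]-\pi_i(v'_i,v_{-i}).
\]
Adding this inequality to the one with $v_i$ and $v_i'$ exchanged gives \emph{weak monotonicity}:
\begin{equation}\label{eq:wmon}
\E\big[(v_i-v_i')(A_i(v_i,v_{-i}))\big]\ \ge\ \E\big[(v_i-v_i')(A_i(v'_i,v_{-i}))\big].
\end{equation}
This is the only consequence of truthfulness that we use.

\subparagraph*{Notation.}
Inequalities between vectors hold coordinatewise. The notations $\tilde O$ and $\tilde\Omega$ hide factors polylogarithmic in $m$. We write $\TV$ for total variation distance and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information, measured in nats.

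\subparagraph*{Probability tools.}
We use the chain rule for mutual information and two standard inequalities.

\begin{theorem}[Chernoff bound without replacement~\cite{Hoe63}]\label{thm:chernoff}
Suppose an $x$ fraction of the entries of a list are marked. Among $s$ entries chosen uniformly without replacement, fewer than $sx/2$ are marked with probability at most $\exp(-sx/8)$.
\end{theorem}

\begin{theorem}[Pinsker's inequality, averaged form]\label{thm:pinsker}
Let $M,S,H$ be random variables with finite ranges. The expected total variation distance between the law of $M$ given $(H,S)$ and the law of $M$ given $H$ is at most $\sqrt{I(M;S\mid H)/2}$.
\end{theorem}

\section{Technical Overview}\label{sec:overview}

We first recall the set sampling process of~\cite{DDLM24}. An adversary chooses a shrinking sequence of sets, of sizes $n_0\ge n_1\ge\cdots$. In step $t$, each element of the current set is sampled independently with probability $p_t$. The process stops at the first nonempty sample. It is shown in~\cite{DDLM24} that this sample has expected size $1+O(\eps)$ if $p_0\le\eps/n_0$ and the probabilities grow by a factor of $1+\eps$ once every $\Theta(1/\eps)$ steps.

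The following way to see a bound of this kind is the one that carries over to auctions. Fix the sequence of sets, suppose that $p_{t+1}\le Kp_t$, and let $\rho_t$ be the probability that the process reaches step $t$. Step $t+1$ contributes
\begin{equation}\label{eq:ssp}
\rho_{t+1}\,p_{t+1}n_{t+1}\ \le\ K\rho_t(1-p_t)^{n_t}p_tn_t\ \le\ K\rho_t\big(1-(1-p_t)^{n_t}\big)\ =\ K(\rho_t-\rho_{t+1})
\end{equation}
to the expected size. The right side telescopes, so the expected size is at most $p_0n_0+K$. In words, \emph{the risk taken in one step is at most $K$ times the progress made in the step before}. At the same time, the probability can reach $1$ in $\log_K(1/p_0)$ steps.

In an auction, the set of bidders who ask for an item need not shrink. When one item becomes expensive, many bidders may move to another. A common sampling probability therefore does not limit the growth of demand. We give each request its own limit, which is $K$ times its own recent sampling probability.

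\subsection{The Protocol}\label{sec:protocol}

Fix $\eps\le1/2$ such that $1/\eps$ is an integer. In a preliminary round, the bidders announce their values for single items. For each item we keep the $m$ bidders who value it most, or all bidders if $n\le m$. This leaves at most $m^2$ bidders. Let $V=\max_{i,j}v_i(\{j\})$. We may assume $V>0$, since otherwise $\OPT=0$. Values are measured in multiples of $\eta=\eps V/m$, and we put $\Lambda=m/\eps$.

\paragraph*{Claims, bids and cells.}
A \emph{claim} is a triple $c=(i,j,\lambda)$, where $i$ is a kept bidder, $j$ is an item and $\lambda\in[\Lambda]$. It stands for an offer of $\lambda\eta$ for item $j$, and we write $|c|=\lambda$. A \emph{bid} of bidder $i$ is a set $b$ of her claims, at most one for each item, such that
\begin{equation}\label{eq:bid}
\eta\sum_{(i,j,\lambda)\in b:\ j\in S}\lambda\ \le\ v_i(S)\qquad\text{for all }S\subseteq[m].
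\end{equation}
The empty set is a bid, and every subset of a bid is a bid.

A \emph{cell} is a pair in $[m]\times[\Lambda]$. The claim $(i,j,\lambda)$ \emph{covers} the cells $(j,1),\dots,(j,\lambda)$. Suppose we select one bid of each bidder and give each item to a bidder with the highest offer for it. By~\eqref{eq:bid}, the welfare is then at least $\eta$ times the number of covered cells.

Let $x$ be a nonnegative vector indexed by claims. For a cell $a$, let $x(a)$ be the sum of $x_c$ over the claims $c$ that cover $a$. We define a potential and its gradient by
\[
G(x)=\sum_{a}\big(1-e^{-x(a)}\big),\qquad w_c(x)=\sum_{a\text{ covered by }c}e^{-x(a)}.
\]
Here $e^{-x(a)}$ plays the part of $\rho_t$ in~\eqref{eq:ssp}. We have $0\le w_c(x)\le|c|$. Since $1-e^{-z}$ is concave and increasing in $z$, all $x\le x'$ satisfy
\begin{equation}\label{eq:concave}
w(x')\le w(x)\qquad\text{and}\qquad \ip{x'-x}{w(x')}\ \le\ G(x')-G(x)\ \le\ \ip{x'-x}{w(x)}.
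\end{equation}

\paragraph*{The main rounds.}
The protocol is given as Algorithm~\ref{alg:main}. Its parameters are
\begin{equation}\label{eq:params}
N=m^3\Lambda^2,\quad L=\ln(N/\eps),\quad \kappa=3\sqrt L,\quad K=\kappa/\eps,\quad T=\left\lceil\frac{L}{\eps\ln\kappa}+\frac{\kappa}{\eps^2}\right\rceil.
\end{equation}
There are at most $m^3\Lambda$ claims, so $\sum_c|c|\le N$. Also $\ln\kappa\ge1$ and $1\le K\le\eps T$.

\begin{algorithm}[t]
\caption{Protocol for XOS bidders}\label{alg:main}
\begin{algorithmic}[1]
\State Run the preliminary round, and set $x_0\gets0$, $h_0\gets0$
\For{$t=0$ \textbf{to} $T-1$}
  \State $q_{t,c}\gets1+\lfloor KNh_{t,c}\rfloor$ for each claim $c$ \Comment{quota}
  \State $\hat x_t\gets x_t+q_t/(NT)$ \Comment{upper bound on $x_{t+1}$}
  \For{\textbf{each} kept bidder, simultaneously}
    \State Start with an empty list
    \For{$N$ steps}
      \State Call $c$ \emph{available} if it occurs in fewer than $q_{t,c}$ bids of the list
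      \State Append a bid $b$ of available claims that maximizes $\sum_{c\in b}w_c(\hat x_t)$
    \EndFor
    \State Write the list on the blackboard
  \EndFor
  \State $y_{t,c}\gets(\text{number of bids of this round that contain }c)/N$ for each claim $c$
  \State $x_{t+1}\gets x_t+y_t/T$ and $h_{t+1}\gets(1-\eps)h_t+\eps y_t$
\EndFor
\State Select one written bid of each kept bidder so as to cover as many cells as possible
\State Give each claimed item to a bidder with the highest selected offer for it
\end{algorithmic}
\end{algorithm}

A list describes a distribution over bids, and $y_{t,c}$ is the probability that a bid sampled from it contains $c$. The vector $h_t$ is a moving average of these probabilities. Everyone can compute $x_t$, $h_t$ and $q_t$ from the blackboard, so each iteration takes one round. The quotas ensure $y_t\le q_t/N$, and hence $x_t\le x_{t+1}\le\hat x_t$.

We say that claim $c$ is \emph{exhausted} in round $t$ if $Ny_{t,c}=q_{t,c}$. The protocol can lose in two ways. Claims of the optimal solution may be exhausted, and the weights are computed at $\hat x_t$ instead of $x_t$. The next two lemmas bound these losses. They hold for any lists that respect the quotas, even adversarial ones.

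\begin{lemma}\label{lem:exhausted}
Every claim is exhausted in at most $4\eps T$ rounds.
\end{lemma}

\begin{lemma}\label{lem:lookahead}
We have $\sum_{t=0}^{T-1}\big(G(\hat x_t)-G(x_t)\big)\le K\,G(x_T)+1$.
\end{lemma}

Lemma~\ref{lem:exhausted} says that a geometrically growing probability soon reaches $1$. Lemma~\ref{lem:lookahead} is the analogue of~\eqref{eq:ssp}.

\subsection{Truthful Mechanisms}

The quotas of a bidder depend on her own earlier messages, so Algorithm~\ref{alg:main} can be manipulated. Without such quotas, the number of bidders who ask for an item can jump from very few to all of them. Our lower bound uses an instance in which this happens many times in a row.

Each valuation has a large part and a small part. The large part is additive over a long random list of items, and it accounts for nearly all of the optimal welfare. The small part, the \emph{bonus}, comes from a binary tree of depth $k$ whose edges are labeled by short lists of items. To earn a bonus, the bidder needs a share of every label on some path from the root to a leaf. One path is \emph{special}. Every other path contains one of $k$ \emph{popular} labels, which occur in all the trees. A bidder cannot recognize her special path from her own tree.

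The popular labels yield a total bonus of at most $k$. A protocol that collects much more must find the special paths, and one round reveals only $O(\log(Cn))$ further edges of them. A protocol without incentives would simply ignore the bonus, but a truthful mechanism cannot. A bidder who knows the other valuations can hide her special labels in her additive list. They look like all the other entries, so a mechanism with ratio $\alpha$ gives her about a $1/\alpha$ share of each. Weak monotonicity then forces an average bonus of $\Omega(1/\alpha)$ under honest reports too. Thus $n/\alpha=O(k)$, where $k=O(r\log(Cn))$.

\subsection{The Choice of $K$ and $T$}

The average $h_{t,c}$ grows by a factor of $\kappa$ whenever $c$ is exhausted. So a claim needs about $L/\ln\kappa$ such rounds to reach probability $1$, and this should be an $\eps$ fraction of $T$. By Lemma~\ref{lem:lookahead}, the pessimistic weights cost about a $K/T$ fraction of the welfare. Since each round contributes only a $1/T$ share of the solution, we can afford a growth factor far above $1+\eps$. The choice $\kappa\approx\sqrt L$ is what saves the factor $\log\log m$.

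\section{Approximation Analysis of the Protocol}\label{sec:approx}

In this section we prove the following theorem, assuming Lemmas~\ref{lem:exhausted} and~\ref{lem:lookahead}. Result~\ref{res:protocol} follows by rescaling $\eps$.

\begin{theorem}\label{thm:protocol}
For XOS bidders, Algorithm~\ref{alg:main} outputs an allocation of welfare at least $(1-1/e-7\eps)\OPT$. It is deterministic, its messages have $\poly(m/\eps)$ bits, and it uses $O\big(\eps^{-2}\log(m/\eps)/\log\log(m/\eps)\big)$ rounds.
\end{theorem}

We first check that the preliminary round and the discretization lose little.

\begin{lemma}\label{lem:benchmark}
There are bids $O_i$ of the kept bidders such that the claims in $O=\bigcup_iO_i$ cover pairwise disjoint sets of cells, and $W=\sum_{c\in O}|c|$ satisfies $\eta W\ge(1-\eps)\OPT$ and $W\ge1$.
\end{lemma}

\begin{proof}
Take an optimal allocation $(A_i^*)$ that gives as few items as possible to discarded bidders. Suppose a discarded bidder $i$ has $A_i^*\neq\emptyset$. We move her items one by one. When item $j$ is moved, one of the $m$ bidders kept for $j$ holds nothing, because there are only $m-1$ other items. We give $j$ to that bidder, who gains at least $v_i(\{j\})$. The total gain is at least $\sum_{j\in A_i^*}v_i(\{j\})\ge v_i(A_i^*)$, which contradicts the choice of the allocation. So only kept bidders receive items.

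Let $\phi_i$ be a clause of $v_i$ for $A_i^*$. Let $O_i$ consist of the triples $(i,j,\lfloor\phi_i(\{j\})/\eta\rfloor)$ with $j\in A_i^*$ whose last entry is positive. These are claims, since $\phi_i(\{j\})\le V=\Lambda\eta$. They satisfy~\eqref{eq:bid}, since $\phi_i\le v_i$. Different claims of $O$ concern different items, so they cover disjoint sets of cells. Rounding down loses at most $m\eta=\eps V\le\eps\OPT$. In particular, the integer $W$ is positive.
\end{proof}

Let $Z_t$ be the set of claims of $O$ that are exhausted in round $t$. We define the \emph{loss} of round $t$ as
\[
E_t=\big(G(\hat x_t)-G(x_t)\big)+\sum_{c\in Z_t}|c|\ \ge\ 0.
\]

\begin{lemma}\label{lem:step}
For every $t$, we have $G(x_{t+1})-G(x_t)\ge\big(W-G(x_t)-E_t\big)/T$.
\end{lemma}

\begin{proof}
The set $O_i\setminus Z_t$ is a bid, and its claims stay available while bidder $i$ builds her list. So each of her $N$ bids has weight at least that of $O_i\setminus Z_t$. Averaging over the list and summing over the bidders gives
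\[
\ip{y_t}{w(\hat x_t)}\ \ge\ \sum_{c\in O\setminus Z_t}w_c(\hat x_t)\ \ge\ \sum_{c\in O}w_c(\hat x_t)-\sum_{c\in Z_t}|c|.
\]
The claims of $O$ cover $W$ cells, each of them once. Therefore
\[
\sum_{c\in O}w_c(\hat x_t)=W-\sum_{a\text{ covered by }O}\big(1-e^{-\hat x_t(a)}\big)\ \ge\ W-G(\hat x_t).
\]
Finally, \eqref{eq:concave} and $x_{t+1}\le\hat x_t$ give $G(x_{t+1})-G(x_t)\ge\ip{y_t}{w(\hat x_t)}/T$. The three inequalities together prove the lemma.
\end{proof}

\begin{lemma}\label{lem:rounding}
The output of Algorithm~\ref{alg:main} has welfare at least $\eta\,G(x_T)$.
\end{lemma}

\begin{proof}
For each kept bidder, select one of her $NT$ written bids uniformly and independently. A claim $c$ is then selected with probability $x_{T,c}$. Fix a cell $a$, and let $\beta_i$ be the probability that the bid of bidder $i$ covers it. A bid has at most one claim covering $a$, so $\sum_i\beta_i=x_T(a)$. Hence $a$ is covered with probability $1-\prod_i(1-\beta_i)\ge1-e^{-x_T(a)}$. It follows that some selection covers at least $G(x_T)$ cells.

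The number of covered cells equals the sum of $|c|$ over the winning claims. Applying~\eqref{eq:bid} to the set of items won by each bidder completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:protocol}]
Lemma~\ref{lem:step} says that $W-G(x_{t+1})\le(1-1/T)(W-G(x_t))+E_t/T$. Since $G(x_0)=0$ and $E_t\ge0$, we get
\[
W-G(x_T)\ \le\ \frac We+\frac1T\sum_{t}E_t\ \le\ \frac We+\frac{K\,G(x_T)+1}{T}+4\eps W,
\]
where the second inequality uses Lemmas~\ref{lem:lookahead} and~\ref{lem:exhausted}. If $G(x_T)\le W$, then the middle term is at most $2\eps W$, because $1\le K\le\eps T$ and $W\ge1$. So in every case $G(x_T)\ge(1-1/e-6\eps)W$. By Lemmas~\ref{lem:benchmark} and~\ref{lem:rounding}, the welfare is at least $(1-1/e-7\eps)\OPT$.

A list takes $O(Nm\log\Lambda)$ bits. The number of rounds is $T+1=O(\eps^{-2}L/\log L)$, and $L=\Theta(\log(m/\eps))$.
\end{proof}

\section{Analysis of the Quota Process}\label{sec:quota}

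We now prove the two lemmas of Section~\ref{sec:protocol}. The only properties of the lists that we use are $0\le y_{t,c}\le1$ and $y_t\le q_t/N$.

\begin{proof}[Proof of Lemma~\ref{lem:exhausted}]
Fix a claim $c$. By induction, $h_{t,c}\le1$ for all $t$. Since $\eps\le1/2$, every round satisfies
\[
h_{t+1,c}\ge(1-\eps)h_{t,c}\ge e^{-2\eps}h_{t,c}.
\]
If $c$ is exhausted in round $t$, then $y_{t,c}=q_{t,c}/N\ge\max\{1/N,\,Kh_{t,c}\}$, and so
\[
h_{t+1,c}\ge\eps y_{t,c}\ge\max\{\eps/N,\ \kappa h_{t,c}\}.
\]
Suppose that $c$ is exhausted in $\tau\ge1$ rounds. The first of them brings the average to at least $\eps/N$. Each later one multiplies it by at least $\kappa$, and each other round by at least $e^{-2\eps}$. Hence $1\ge h_{T,c}\ge(\eps/N)\kappa^{\tau-1}e^{-2\eps T}$. By~\eqref{eq:params},
\[
\tau\ \le\ 1+\frac{L}{\ln\kappa}+\frac{2\eps T}{\ln\kappa}\ \le\ \eps T+\eps T+2\eps T.\qedhere
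\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lookahead}]
We have $q_{t,c}/N\le Kh_{t,c}+1/N$ and $\sum_cw_c(x_t)\le\sum_c|c|\le N$. So~\eqref{eq:concave} gives
\begin{equation}\label{eq:risk}
G(\hat x_t)-G(x_t)\ \le\ \frac KT\ip{h_t}{w(x_t)}+\frac1T.
\end{equation}
We charge the first term to the progress of earlier rounds. For $t'<t$ we have $x_{t'+1}\le x_t$, so by~\eqref{eq:concave},
\[
\frac1T\ip{y_{t'}}{w(x_t)}\ \le\ \frac1T\ip{y_{t'}}{w(x_{t'+1})}\ \le\ G(x_{t'+1})-G(x_{t'}).
\]
Now $h_t=\sum_{t'<t}\eps(1-\eps)^{t-1-t'}y_{t'}$. For a fixed $t'$, these coefficients sum over $t$ to at most $1$. Therefore
\[
\frac1T\sum_{t=0}^{T-1}\ip{h_t}{w(x_t)}\ \le\ \sum_{t'=0}^{T-1}\big(G(x_{t'+1})-G(x_{t'})\big)=G(x_T).
\]
Summing~\eqref{eq:risk} over $t$ proves the lemma.
\end{proof}

\section{Lower Bound for Truthful Mechanisms}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $\alpha,r,C\ge1$ and $n\ge2$ be integers, let $\ell=\lceil\log_2(Cn^6)\rceil$, and let $m\ge512\,\alpha^2n^3\ln^2n$. Suppose that a mechanism for $n$ XOS bidders and $m$ items is truthful in expectation, has ratio $\alpha$, and uses $r$ rounds in which every message is a $C$-bit string. Then
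\[
\alpha\, r\,\ell\ \ge\ n/512.
\]
\end{theorem}

The conclusion is trivial if $\alpha\ge n/512$, and otherwise $m\ge n^6$ implies the condition on $m$. So Result~\ref{res:lower} follows, after rounding the ratio up to an integer.

Fix such a mechanism, and assume for a contradiction that $\alpha r\ell<n/512$. We set
\[
k=r\ell+1,\qquad s=\lceil64\alpha\ln(2k)\rceil,\qquad d=ks,\qquad p=\frac1{128\alpha d},\qquad D=1024\,\alpha^2d^2.
\]
Then $\alpha k<n/256$ and $s\le128\alpha\ln n$, so $d\le(n\ln n)/2$. We will use the consequences
\begin{equation}\label{eq:lbparams}
r\le n,\qquad d\le D,\qquad pD=8\alpha d,\qquad m\ge2nD.
\end{equation}

\subsection{The Hard Distribution}

For a list $Q$ of items and a set $S$, let $Q(S)$ be the number of entries of $Q$ that lie in $S$, counted with repetitions. This is an additive function of $S$. A \emph{label} is a list of $s$ items, and a \emph{random label} is a uniform element of $[m]^s$.

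A \emph{tree} $\Gamma$ is a complete binary tree of depth $k$ with a label on each edge. By a \emph{path} we mean a path from the root to a leaf. The \emph{bonus} of a set $S$ is
\[
g_\Gamma(S)=\max_{\text{paths}}\ \min_{\text{labels }B\text{ on the path}}\frac{B(S)}{s}\ \in[0,1].
\]
A list $Q$ of $D$ items and a tree $\Gamma$ define the valuation
\[
v_{Q,\Gamma}(S)=p\cdot Q(S)+d\cdot\ind{S\ne\emptyset}+g_\Gamma(S).
\]
The bonus alone has strong complementarities. The middle term is a familiar device for masking them.

\begin{observation}
Every valuation $v_{Q,\Gamma}$ is XOS.
\end{observation}

\begin{proof}
It suffices to show that $f(S)=d\cdot\ind{S\ne\emptyset}+g_\Gamma(S)$ is XOS. Fix $S\ne\emptyset$. The function $g_\Gamma$ is monotone, and at most $d$ items occur on a path. So there is a nonempty $U\subseteq S$ with $|U|\le d$ and $g_\Gamma(U)=g_\Gamma(S)$.

Let $\phi$ give the value $f(S)/|U|$ to each item of $U$ and $0$ to all other items. Then $\phi(S)=f(S)$. If $S'\supseteq U$, then $\phi(S')=f(U)\le f(S')$. If $S'$ is nonempty and misses an item of $U$, then $\phi(S')\le(1-1/d)(d+1)<d\le f(S')$. Hence $\phi$ is a clause for $S$.
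\end{proof}

We draw the trees $\Gamma_1,\dots,\Gamma_n$ from the following distribution $\mu_k$.
\begin{enumerate}
\item Draw independent random labels $P_1,\dots,P_k$, the \emph{popular} labels.
\item For each bidder $i$ independently, draw a uniformly random \emph{special path} in her tree.
\item For each $i$ and each $t\in[k]$, put $P_t$ on the sibling of the $t$-th edge of the special path of $i$.
\item Put independent random labels on all other edges. We write $B_{i,1},\dots,B_{i,k}$ for the labels on the special path of $i$, starting at the root.
\end{enumerate}
Independently, we draw uniform lists $Q_1,\dots,Q_n\in[m]^D$. Bidder $i$ has the valuation $v_i=v_{Q_i,\Gamma_i}$. She is not told her special path or the popular labels. The following facts are immediate from the construction.

\begin{observation}\label{obs:dist}
For each bidder $i$:
\begin{enumerate}
\item[(a)] The labels of $\Gamma_i$ are independent random labels, and $\Gamma_i$ is independent of the special path of $i$.
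\item[(b)] The labels $B_{i,1},\dots,B_{i,k}$ are independent random labels. They are independent of the popular labels, of the other trees, and of all the lists.
\item[(c)] Every path of $\Gamma_i$ other than the special one carries a popular label.
\end{enumerate}
\end{observation}

Let $A_i=A_i(v_i,v_{-i})$ be the bundle that the mechanism gives to bidder $i$. We bound the expected total bonus $\sum_i\E[g_{\Gamma_i}(A_i)]$ from both sides. Expectations are over the valuations and the coins of the mechanism.

\subsection{A Truthful Mechanism Collects a Large Bonus}

Let $X_i=Q_i(A_i)/D$ be the fraction of her list that bidder $i$ receives.

\begin{lemma}\label{lem:fraction}
We have $\sum_i\E[X_i]\ge n/(4\alpha)$.
\end{lemma}

\begin{proof}
Each of the $nD$ entries of the lists differs from all the others with probability at least $1-nD/m\ge1/2$. Giving each such item to the owner of the entry shows that $\E[\OPT]\ge pnD/2$. The welfare of the mechanism is at most $pD\sum_iX_i+n(d+1)$. Hence, by~\eqref{eq:lbparams},
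\[
\sum_i\E[X_i]\ \ge\ \frac n{2\alpha}-\frac{2nd}{pD}\ =\ \frac n{4\alpha}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:large}
We have $\sum_i\E[g_{\Gamma_i}(A_i)]\ge n/(128\alpha)$.
\end{lemma}

\begin{proof}
Fix a bidder $i$, and abbreviate $Q=Q_i$, $\Gamma=\Gamma_i$ and $A=A_i$. We define a false report. Let $Q'$ be $Q$ with its first $d=ks$ entries replaced by the concatenation of $B_{i,1},\dots,B_{i,k}$. Let $\Gamma'$ be a new tree, drawn by steps 2--4 with the same popular labels and fresh randomness. Put $v'=v_{Q',\Gamma'}$, $A'=A_i(v',v_{-i})$ and $X'=Q'(A')/D$.

By Observation~\ref{obs:dist}(b), the list $Q'$ is uniform in $[m]^D$ and independent of $(\Gamma',v_{-i})$. So $(Q',\Gamma',v_{-i})$ has the same distribution as $(Q,\Gamma,v_{-i})$. In particular,
\begin{equation}\label{eq:same}
\E[X']=\E[X_i]\qquad\text{and}\qquad\E[g_{\Gamma'}(A')]=\E[g_\Gamma(A)].
\end{equation}

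We first show that the false report earns a bonus in the true tree. The valuation $v'$ does not depend on the order of $Q'$. Condition on the multiset of entries of $Q'$, on $\Gamma'$, on $v_{-i}$, and on the coins of the mechanism. This fixes $A'$ and $X'$, while the order of $Q'$ remains uniformly random. So each $B_{i,t}$ consists of $s$ entries of $Q'$ chosen uniformly without replacement.

Suppose that $X'\ge1/(8\alpha)$. By Theorem~\ref{thm:chernoff}, each event $B_{i,t}(A')<sX'/2$ has probability at most $\exp(-s/(64\alpha))\le1/(2k)$. With probability at least $1/2$ none of these $k$ events occurs, and then the special path shows that $g_\Gamma(A')\ge X'/2$. The conditional expectation of $g_\Gamma(A')$ is thus at least $X'/4$. For smaller $X'$ it is at least $0$. In both cases it is at least $(X'-1/(8\alpha))/4$, and so
\begin{equation}\label{eq:lie}
\E[g_\Gamma(A')]\ \ge\ \frac14\left(\E[X_i]-\frac1{8\alpha}\right).
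\end{equation}

We now use truthfulness. For every set $S$,
\[
(v_i-v')(S)=p\big(Q(S)-Q'(S)\big)+g_\Gamma(S)-g_{\Gamma'}(S),\qquad\text{where }|Q(S)-Q'(S)|\le d.
\]
Apply~\eqref{eq:wmon} to each outcome of $(v_i,v',v_{-i})$ and take expectations. Since $g_{\Gamma'}\ge0$, this gives
\[
\E[g_\Gamma(A)]+pd\ \ge\ \E[g_\Gamma(A')]-\E[g_{\Gamma'}(A')]-pd.
\]
With~\eqref{eq:same}, \eqref{eq:lie} and $pd=1/(128\alpha)$, we obtain
\[
2\,\E[g_{\Gamma_i}(A_i)]\ \ge\ \frac{\E[X_i]}4-\frac1{32\alpha}-\frac1{64\alpha}.
\]
By Lemma~\ref{lem:fraction}, the right side sums over $i$ to at least $\frac n{16\alpha}-\frac{3n}{64\alpha}=\frac n{64\alpha}$.
\end{proof}

\subsection{A Protocol with Few Rounds Collects a Small Bonus}

This subsection does not use truthfulness. Keep $n,m,s,C$ and $\ell$ fixed, and consider the following game for any depth $j\ge1$. Trees of depth $j$ are drawn from $\mu_j$, and bidder $i$ sees only $\Gamma_i$. The bidders run a protocol with $C$-bit messages, and the referee outputs an allocation $(A_i)$. The \emph{score} is
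\[
\sum_i\frac{B_{i,j}(A_i)}{s}\ \in[0,n].
\]
It measures how much each bidder gets of the last label on her special path. Let $\val(j,t)$ be the largest expected score of a $t$-round protocol. Randomness does not increase this value, since the coins can be fixed by averaging.

\begin{observation}\label{obs:zero}
For every $j\ge1$, we have $\val(j,0)\le1$.
\end{observation}

\begin{proof}
Without messages, the allocation is independent of the labels. So the expected score is $\sum_i|A_i|/m\le1$.
\end{proof}

\begin{lemma}\label{lem:elimination}
For all $j\ge1$ and $t\ge0$, we have $\val(j+\ell,t+1)\le\val(j,t)+n^2\sqrt{C/2^\ell}$.
\end{lemma}

\begin{proof}
Fix an optimal deterministic protocol with $t+1$ rounds for depth $j+\ell$. Let $M_i$ be the first message of bidder $i$, which is a function of $\Gamma_i$.

The tree $\Gamma_i$ consists of the labels $U_i$ on its first $\ell$ levels and of subtrees $\Gamma_{i,1},\dots,\Gamma_{i,2^\ell}$ of depth $j$. Let $\sigma_i$ be the index of the subtree that the special path enters. Define
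\[
H_i=\big(U_i,\ \sigma_i,\ (\Gamma_{i,\sigma})_{\sigma<\sigma_i}\big),\qquad S_i=\Gamma_{i,\sigma_i},\qquad R_i=(\Gamma_{i,\sigma})_{\sigma>\sigma_i}.
\]
Write $H=(H_i)_i$ and $M=(M_i)_i$. Let $Y$ consist of $S_1,\dots,S_n$ together with the parts of the special paths inside them. The construction of $\mu_{j+\ell}$ gives two properties.
\begin{enumerate}
\item[(i)] $Y$ is an instance drawn from $\mu_j$, and it is independent of $H$.
\item[(ii)] Given $(H,Y)$, all labels in $R_1,\dots,R_n$ are independent random labels. Hence the pairs $(M_i,R_i)$ are conditionally independent, and the law of the $i$-th pair depends only on $(H_i,S_i)$.
\end{enumerate}

We first show that $M_i$ says little about $S_i$. By Observation~\ref{obs:dist}(a), $\sigma_i$ is uniform and independent of $\Gamma_i$. So the chain rule gives
\[
I(M_i;S_i\mid H_i)=\frac1{2^\ell}\sum_{\sigma=1}^{2^\ell}I(M_i;\Gamma_{i,\sigma}\mid U_i,\Gamma_{i,1},\dots,\Gamma_{i,\sigma-1})=\frac{I(M_i;\Gamma_{i,1},\dots,\Gamma_{i,2^\ell}\mid U_i)}{2^\ell}\le\frac C{2^\ell}.
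\]
Given $(H,Y)$, draw $\tilde M_1,\dots,\tilde M_n$ independently, where $\tilde M_i$ has the law of $M_i$ given $H_i$ alone. The total variation distance between two product distributions is at most the sum of the distances between their factors. By (ii) and Theorem~\ref{thm:pinsker},
\begin{equation}\label{eq:tv}
\TV\big((H,Y,M),\ (H,Y,\tilde M)\big)\ \le\ n\sqrt{C/2^\ell}.
\end{equation}

We now build a $t$-round protocol for an instance $Y$ drawn from $\mu_j$, in which bidder $i$ holds $S_i$. By (i), the pair $(H,\tilde M)$ is independent of $Y$, so it can be drawn with public coins. Bidder $i$ then uses private coins to draw $\tilde R_i$ from the law of $R_i$ given $H_i$, $S_i$ and $M_i=\tilde M_i$. If this condition has probability zero, she picks $\tilde R_i$ arbitrarily. She now holds a tree of depth $j+\ell$. The bidders and the referee treat $\tilde M$ as the first round of the original protocol, and they run its remaining $t$ rounds.

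By (ii), the same procedure applied to $(H,Y,M)$ reproduces the original execution exactly in distribution. The last special labels of the large trees are those of $Y$, so the two games use the same score. The score lies in $[0,n]$, so by~\eqref{eq:tv} the expected scores differ by at most $n^2\sqrt{C/2^\ell}$.
\end{proof}

\begin{lemma}\label{lem:small}
The allocation of the mechanism satisfies $\sum_i\E[g_{\Gamma_i}(A_i)]\le k+2$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:dist}(c), every path of $\Gamma_i$ carries $B_{i,k}$ or a popular label. Therefore
\[
\sum_ig_{\Gamma_i}(A_i)\ \le\ \sum_i\frac{B_{i,k}(A_i)}s+\sum_{t=1}^k\sum_i\frac{P_t(A_i)}s.
\]
The sets $A_i$ are disjoint, so the double sum is at most $k$.

The first sum is the score of an $r$-round protocol for the game of depth $k$. In this protocol, bidder $i$ draws $Q_i$ with private coins and follows the mechanism with the valuation $v_{Q_i,\Gamma_i}$. Since $k=r\ell+1$, Observation~\ref{obs:zero} and $r$ applications of Lemma~\ref{lem:elimination} give
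\[
\val(k,r)\ \le\ 1+rn^2\sqrt{C/2^\ell}\ \le\ 1+r/n\ \le\ 2.\qedhere
\]
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Lemmas~\ref{lem:large} and~\ref{lem:small} give $n/(128\alpha)\le k+2=r\ell+3\le4r\ell$. This contradicts the assumption $\alpha r\ell<n/512$.
\end{proof}

\begin{corollary}\label{cor:items}
Consider a mechanism for $m$ items and any number $n\le m$ of XOS bidders that is truthful in expectation and has messages of $\poly(m)$ bits. If its ratio is $\poly\log m$, then it needs $\tilde\Omega(m^{1/3})$ rounds. If it uses $\poly\log m$ rounds, then its ratio is $\tilde\Omega(m^{1/5})$.
\end{corollary}

\begin{proof}
Round the ratio $\alpha$ up to an integer, and note that $\ell=O(\log m)$. For the first statement, apply Theorem~\ref{thm:lower} with $n=\lfloor(m/(512\alpha^2\ln^2m))^{1/3}\rfloor$. For the second, take $n=\lfloor m^{1/5}/\ln m\rfloor$. Either $\alpha\ge n/512$, or $512\alpha^2n^3\ln^2n\le m$ and Theorem~\ref{thm:lower} gives $\alpha\ge n/(512r\ell)$.
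\end{proof}

\end{document}
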